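\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[hidelinks]{hyperref}
\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\Cone}{\mathcal C}
\newcommand{\R}{\mathcal R}
\newcommand{\Sg}{\mathcal S}

\title{Ergodic billiards without absolute focusing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a focusing wall of a hyperbolic billiard need not be absolutely focusing, contrary to a conjecture of Bunimovich. Our tables are strictly convex. They are bounded by a circular arc and a nearly flat arc of a hyperbola, which turns some parallel beams into diverging ones. We prove uniform expansion in an invariant cone family, control the singularity curves, and deduce the Bernoulli property. All of this persists when the hyperbola is perturbed.
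\end{abstract}
\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

We prove that the billiard in Figure~\ref{fig:table} is hyperbolic and ergodic for suitable parameters, although its lower wall is not absolutely focusing.

\begin{figure}[ht]
\begin{tikzpicture}[scale=0.9]
\draw[thick] (1,0) arc (-60:240:2);
\draw[thick,domain=-1:1,samples=41] plot (\x,{0.2*(sqrt(0.25+\x*\x)-sqrt(1.25))});
\draw[dashed] (0,0)--(0,1.732)--(1,0);
\node[above] at (0,1.732) {$O$};
\node at (0.2,1.0) {$\phi$};
\node[below left] at (-1,0) {$A$};
\node[below right] at (1,0) {$B$};
\node[below] at (0,-0.15) {$\Gamma$};
\node[right] at (2,1.8) {$C$};
\end{tikzpicture}
\caption{The table $\Omega(\phi,\e,g)$.}\label{fig:table}
\end{figure}

Bunimovich discovered that focusing walls produce hyperbolicity when beams have room to pass through their foci and spread again \cite{Bu79}. Wojtkowski \cite{Wo86} and Markarian \cite{Ma88} found noncircular walls with this effect, and Donnay \cite{Do91} and Bunimovich \cite{Bu92} isolated the general condition. An arc is \emph{absolutely focusing} if every infinitesimal parallel beam that falls on it is converging after the last of its consecutive reflections there. Such arcs, placed far enough from the other walls, give hyperbolic billiards, whose ergodic theory is developed in \cite{DM17}.

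Bunimovich proposed that absolute focusing is also \emph{necessary} for a focusing arc to be a wall of a hyperbolic billiard \cite{Bu03}. The main evidence is due to Bunimovich and Grigo \cite{BG10}. They showed that when the condition fails, stable periodic orbits can occur no matter how long the free paths are.

The other classical requirement, that the walls be far apart, has been relaxed. Bussolari and Lenci \cite{BL08} did so with the help of dispersing walls. Asymmetric lemon billiards do so with two circular arcs. Their hyperbolicity is due to Bunimovich, Zhang and Zhang \cite{BZZ16} and to Jin and Zhang \cite{JZ21}, and Fan and Hasselblatt proved uniform hyperbolicity and ergodicity \cite{FH25,FH26a,FH26b}. The focusing walls in these works are circular, hence absolutely focusing. Grigo \cite{Gr26} found stable periodic orbits in tables close to lemons, so the shape of the flatter wall matters. We know of no earlier hyperbolic billiard with a smooth focusing wall that is not absolutely focusing.

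A \emph{profile} is a function $g\in C^\infty[-1,1]$ with $g''>0$ and $g(\pm1)=0$. Let $A=(-1,0)$, $B=(1,0)$ and $O=(0,\cot\phi)$. Let $C$ be the part above the $x$-axis of the circle with center $O$ through $A$ and $B$, and let $\Gamma$ be the graph of $\e g$. We write $\Omega(\phi,\e,g)$ for the table bounded by $C$ and $\Gamma$.

\begin{ltheorem}\label{thm:A}
Let $0<a<1$ and $g_a(x)=\sqrt{a^2+x^2}-\sqrt{a^2+1}$. There are a $C^\infty$-neighborhood $\G$ of $g_a$ in the set of profiles and a $\phi_0>0$ with the following property. For every $\phi\in(0,\phi_0)$ there is an $\e_0>0$ such that, for all $g\in\G$ and $\e\in(0,\e_0)$, the table $\Omega(\phi,\e,g)$ is strictly convex and:
\begin{enumerate}
\item The wall $\Gamma$ is not absolutely focusing. Some parallel beam is diverging when it leaves $\Gamma$.
\item There is an invariant cone family whose vectors expand uniformly exponentially in the number of returns from $\Gamma$ to $C$. The Lyapunov exponents are nonzero almost everywhere.
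\item The billiard map is ergodic, and indeed Bernoulli.
\end{enumerate}
Items (2) and (3) hold with $g_a$ replaced by any admissible profile (Definition~\ref{def:adm}).
\end{ltheorem}

The strategy comes from \cite{FH25}. One regards the table as a perturbation of the truncated disk, where $\e=0$. The perturbation fails to be small only in a bad region of orbits close to the chord $\overline{AB}$. A passage through that region is estimated together with the neighboring reflections on the circle, a device that goes back to \cite{BZZ16}. Alignment of singularity curves then leads to ergodicity.

What we add is that the bad region tests the wall against essentially one beam. For small $\phi$, orbits in that region make many reflections on $C$ before and after they meet $\Gamma$. Their unstable and stable beams are therefore both focused near the \emph{midpoint} of $\overline{AB}$. So the wall must not refocus a beam from this midpoint at the same point, but what it does to parallel beams is irrelevant. This does not conflict with \cite{BG10}, because our free paths cannot be lengthened at will. The price is that $\phi$ and $\e$ are small and not explicit, and that $C$ remains an exact circle.

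\begin{proof}[Proof of Theorem~\ref{thm:A}]
For small $\e$, the arc $\Gamma$ lies in the disk and both corner angles are less than $\pi$, so the table is strictly convex. Proposition~\ref{prop:hyp} shows that $g_a$ is admissible, and Proposition~\ref{prop:notAF} gives (1). For any admissible profile, Proposition~\ref{prop:unif} gives (2) and Proposition~\ref{prop:global} gives (3).
\end{proof}

\subsection{Structure of this paper}
Section~\ref{sec:prelim} fixes notation and defines admissibility. Section~\ref{sec:exp} states the estimate needed in the bad region and derives uniform expansion from it, case by case. Section~\ref{sec:approx} proves that estimate. Section~\ref{sec:hyp} treats the hyperbola. Section~\ref{sec:sing} controls the singularity curves, and Section~\ref{sec:erg} proves local and global ergodicity.

\section{Preliminaries}\label{sec:prelim}

\begin{notation}[Phase space, series, beams]\label{not:basic}\hfill
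\begin{itemize}
\item The radius of $C$ is $r=1/\sin\phi$. The phase space $M=M_C\sqcup M_\Gamma$ has coordinates $(s,\theta)$, where $s$ is arc length and $\theta\in[0,\pi]$ is the angle with the counterclockwise tangent. We use the Euclidean norm $\|\cdot\|$ in these coordinates. The billiard map $\F$ preserves $\sin\theta\,ds\,d\theta$, and time reversal conjugates it to $\F^{-1}$.
\item A \emph{series} is a maximal run of consecutive reflections on one wall. It has an incoming and an outgoing line. Orbits may start or stop at a corner, and a run that is cut short in this way is also a series.
\item A \emph{generalized orbit} is a limit of orbit segments with a fixed sequence of walls, such that no angle tends to $0$ or $\pi$. Its reflection points may be corners. Sections~\ref{sec:exp} and~\ref{sec:approx} apply to generalized orbits as well.
\item A tangent vector $(\delta s,\delta\theta)$ defines a \emph{beam}, that is, a Jacobi field $J$. It is an affine function of arc length on each line of the orbit. At a reflection point with curvature $\kappa$, its values before and after are
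\begin{equation}\label{eq:J}
(J,J')^-=(\sin\theta\,\delta s,\ \kappa\,\delta s-\delta\theta),\qquad
(J,J')^+=(-\sin\theta\,\delta s,\ \kappa\,\delta s+\delta\theta).
\end{equation}
We ignore the overall sign of a beam. Then $J$ is continuous at a reflection, and $J'$ jumps by $-\lambda J$, where $\lambda=2\kappa/\sin\theta$. The area form is $dJ\wedge dJ'$ up to a fixed sign.
\item A beam is \emph{focused} where $J=0$, \emph{parallel} if $J'=0$, and \emph{diverging} where $JJ'>0$.
\item Let $f$ lie on the incoming line and $f'$ on the outgoing line of a $\Gamma$-series. Then $D(f,f')$ denotes the value at $f'$ of the beam with $J(f)=0$ and $J'(f)=1$. Time reversal preserves $|D|$.
\end{itemize}
\end{notation}

\begin{notation}[Circle series]\label{not:circle}
Consider a $C$-series with $k$ reflections. Each of its lines cuts a chord of length $2d$ from the full circle, where $d=r\sin\theta$. Record a beam by its data $(J,J')$ at the midpoints of these chords. One reflection then acts by $(J,J')\mapsto(J,J'+2J/d)$. Put
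\[
h=k/d\ge 1/r.
\]
The \emph{middle data} of the beam are the numbers $(J,K)$ for which its data are $(J,K-hJ)$ on the incoming line and $(J,K+hJ)$ on the outgoing line. We set $Q=JK$. Time reversal changes the sign of $Q$. By \eqref{eq:J} we have $|\delta\theta|=|J|/d$, so the vector $v$ of the beam at any reflection of the series satisfies
\begin{equation}\label{eq:circnorm}
|J|/r\le\|v\|\le \mathrm{const}\cdot(h|J|+|K|).
\end{equation}
\end{notation}

\begin{remark}\label{rem:periodic}
A $C$-series follows a rotation of the full circle until that rotation reaches the closed lower arc from $A$ to $B$. If this never happens in one time direction, then the rotation orbit is not dense, so it is periodic. Hence an orbit that does not stop at a corner either is periodic on $C$ or meets $\Gamma$ infinitely often.
\end{remark}

We orient $\Gamma$-series from left to right, reversing time if necessary. Then $A$ lies on or below the incoming line, and $B$ lies on or below the outgoing line. If $A$ is on the incoming line and is not the first reflection point, we call it an \emph{entry corner}. We define an \emph{exit corner} $B$ likewise. A $\Gamma$-series with $n$ reflections \emph{contains a chord} if $n\ge2$ or if it has an entry or exit corner.

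In the coordinates $(x,\eta)=(x,y/\e)$, the wall $\Gamma$ is the graph of $g$. The slopes $p_\mp$ before and after a reflection satisfy
\[
\arctan\e p_-+\arctan\e p_+=2\arctan\e g'(x).
\]
As $\e\to0$, lengths become differences of $x$-coordinates, and the law of reflection becomes
\begin{equation}\label{eq:flat}
p_-+p_+=2g'(x),\qquad \lambda=\frac{4g''(x)}{p_+-p_-}.
\end{equation}
A \emph{flat series} is a run of reflections on the graph of $g$ under the law \eqref{eq:flat}, with $p_+>p_-$, such that $A$ and $B$ lie on or below the incoming and the outgoing line, respectively. The quantity $D$ is defined for flat series as before. The \emph{center} of a line is its point with $x=0$.

\begin{definition}\label{def:adm}
A profile is \emph{admissible} if $D(f,f')\neq0$ along every flat series, whenever $f$ is an entry corner or the center of the incoming line, and $f'$ is an exit corner or the center of the outgoing line. If $n=1$, this is required only when $f$ or $f'$ is a corner.
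\end{definition}

\section{Expansion estimates}\label{sec:exp}

Fix an admissible profile $g_0$. The following proposition contains all that we need to know about $\Gamma$. It is proved in Section~\ref{sec:approx}.

\begin{proposition}\label{prop:gamma}
There are a neighborhood $\G$ of $g_0$ and constants $\delta,c,\Lambda,\e_1>0$, with $\Lambda\delta\le1$, such that for $g\in\G$ and $\e<\e_1$ every $\Gamma$-series has the following properties.
\begin{enumerate}
\item If $n=1$, then $\sin\theta\ge c\e$ and $\lambda\le\Lambda$.
\item Suppose that the series contains a chord. Then $\sin\theta\le\Lambda\e$ at all its reflections. Moreover $|D(f,f')|\ge c$ whenever $f$ is an entry corner or has $|x|\le\delta$, and $f'$ is an exit corner or has $|x|\le\delta$. If $n=1$, we require here that $f$ or $f'$ be a corner.
\item Let $n\ge2$, and let $f$ and $f'$ both have $|x|\le\delta$. If a beam is focused at $f$, then its vector $v$ at any reflection of the series satisfies $\|v\|\le(\Lambda/\e)|J(f')|$.
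\end{enumerate}
\end{proposition}

These constants do not depend on $\phi$. From now on, $\phi<\phi_0:=\min\{\delta/4,1/2\}$ is fixed, $g\in\G$, and $\e$ is small in terms of $\phi$ and $\G$.

\subsection{The bad region}
A \emph{passage} consists of a $C$-series, the following $\Gamma$-series, and the next $C$-series. We index the two $C$-series by $0$ and $1$. Let $m_0$ and $m_1$ be the midpoints of the chords that the incoming and outgoing lines of the $\Gamma$-series cut from the full circle. In terms of arc length on these lines, put
\[
u_0=m_0-1/h_0,\qquad u_1=m_1+1/h_1.
\]
Beams with $Q\ge0$ in series $0$ are those focused in $[u_0,m_0]$. Beams with $Q\le0$ in series $1$ are those focused in $[m_1,u_1]$.

Given $\theta_0>0$, call a $\Gamma$-series \emph{grazing} if $\sin\theta<\theta_0$ at all its reflections. For small $\e$, every series that contains a chord is grazing.

\begin{lemma}[Bad region]\label{lem:bad}
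There is a $\theta_0\le\delta/(2r)$ such that the following holds for small $\e$. If a $C$-series directly follows a grazing $\Gamma$-series, then $1/h_1\le\delta/2$, and $|x|\le\delta$ on $[m_1,u_1]$. If it directly precedes one, then $1/h_0\le\delta/2$, and $|x|\le\delta$ on $[u_0,m_0]$.
\end{lemma}

\begin{proof}
By time reversal it suffices to treat the first case. If $\theta_0$ and $\e$ are small, then the outgoing line is close to the $x$-axis. We may therefore assume that $m_1$ is within $\delta/2$ of the origin, that $d\le2$, that the chord subtends an angle of at most $4\phi$ at $O$, and that it meets $C$ within the angle $\phi$ of $B$. The reflection points now advance counterclockwise along $C$, which subtends the angle $2\pi-2\phi$. So the series has $k\ge(2\pi-3\phi)/(4\phi)\ge1/\phi$ reflections. Hence $1/h_1=d/k\le2\phi\le\delta/2$.
\end{proof}

\subsection{Invariant cones}
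Every passage falls into one of three cases:
\[
\text{(a) $n=1$, not grazing;}\qquad\text{(b) $n=1$, grazing;}\qquad\text{(c) $n\ge2$.}
\]

\begin{proposition}\label{prop:passage}
There is a constant $c_1>0$, depending on the table, such that $|D|\ge c_1$ on $[u_0,m_0]\times[m_1,u_1]$ for every passage.
\end{proposition}

\begin{proof}
Case (c) follows from Lemma~\ref{lem:bad} and Proposition~\ref{prop:gamma}(2).

Let $n=1$. Denote by $q$ the reflection point, by $\nu$ the inward unit normal there, and by $e_0,e_1$ the velocities before and after. The signed distance from $m_0$ via $q$ to $m_1$ is
\[
\ell=(q-O)\cdot e_0+(O-q)\cdot e_1=2\sin\theta\;(O-q)\cdot\nu.
\]
For small $\e$ this gives $\cot\phi\,\sin\theta\le\ell\le2r\sin\theta$. Let $\alpha$ be the signed distance from $f$ to $q$, and $\beta$ that from $q$ to $f'$. Then $\ell\le\alpha+\beta\le\ell+1/h_0+1/h_1$, and
\begin{equation}\label{eq:single}
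D(f,f')=\alpha+\beta-\lambda\alpha\beta\ge(\alpha+\beta)\Big(1-\frac{\lambda(\alpha+\beta)}4\Big).
\end{equation}
In case (a) we have $\alpha+\beta\le4r$ and $\lambda\le2\e\max g''/\theta_0$, so $\lambda(\alpha+\beta)\le2$ for small $\e$. In case (b), Lemma~\ref{lem:bad} gives $\alpha+\beta\le2\delta$, so $\lambda(\alpha+\beta)\le2\Lambda\delta\le2$. In both cases \eqref{eq:single} and Proposition~\ref{prop:gamma}(1) give $D\ge\ell/2\ge\frac12c\e\cot\phi$.
\end{proof}

\begin{corollary}\label{cor:cone}
There is a $c_2>0$ such that, in every passage, a beam with $Q_0\ge0$ satisfies
\begin{equation}\label{eq:cone}
|J_1|\ge c_1(h_0|J_0|+|K_0|),\qquad
Q_1\ge c_2^2(J_0^2+K_0^2),\qquad
Q_1\ge(1+2c_2^2)Q_0.
\end{equation}
\end{corollary}

\begin{proof}
The beam with middle data $(0,1)$ leaves series $0$ focused at $m_0$, with $J'=1$. The beam with middle data $(1,0)$ leaves it focused at $u_0$, with $J'=h_0$. On the outgoing line of the $\Gamma$-series we have $J_1=J(m_1)$ and $K_1=h_1J(u_1)$. So the passage acts on middle data by
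\[
\pm\begin{pmatrix}h_0D(u_0,m_1)&D(m_0,m_1)\\ h_0h_1D(u_0,u_1)&h_1D(m_0,u_1)\end{pmatrix}.
\]
By Proposition~\ref{prop:passage} the four entries have the same sign, and their moduli are at least $c_2:=c_1/r^2$. This gives the first two inequalities. The third follows because the determinant is $1$.
\end{proof}

Let $M^\circ\subset M_C$ be the open set of points whose $C$-series is preceded and followed by a reflection at an interior point of $\Gamma$. On $M^\circ$ the middle data depend continuously on the tangent vector. We define
\[
\Cone=\{Q\ge0\},\qquad \Cone'=\{Q\le0\}.
\]
The form $Q$ is constant along a series. So by Corollary~\ref{cor:cone}, $\Cone$ is a continuous invariant cone field on $M^\circ$.

\subsection{Expansion in the Euclidean norm}

\begin{proposition}[Uniform expansion]\label{prop:unif}
There are $c_3>0$ and $\mu>1$ with the following property. Suppose that a beam has $Q\ge0$ in some $C$-series. Let $v$ be its vector at a reflection of that series or of the following $\Gamma$-series. Let $w$ be its vector at a reflection of the $j$-th later $C$-series, $j\ge1$. Then
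\[
\|w\|\ge c_3\,\mu^j\,\|v\|.
\]
In particular, the Lyapunov exponents of $\F$ are nonzero almost everywhere.
\end{proposition}

\begin{proof}
Here $\lesssim$ and $\gtrsim$ allow constants that depend on the table. We first show that $\|v\|\lesssim|J_1|$.
\begin{itemize}
\item If $v$ is based on $C$, this follows from \eqref{eq:circnorm} and \eqref{eq:cone}.
\item If $v$ is based on $\Gamma$ and $n=1$, then $\sin\theta\ge c\e$. So \eqref{eq:J} gives $\|v\|\lesssim h_0|J_0|+|K_0|\lesssim|J_1|$.
\item If $v$ is based on $\Gamma$ and $n\ge2$, we apply Proposition~\ref{prop:gamma}(3) with $f'=m_1$.
\end{itemize}
Next, \eqref{eq:cone} gives $|J_2|\gtrsim|J_1|$ and $Q_2\gtrsim J_1^2$. With $\mu^2=1+2c_2^2$, it also gives
\[
|J_j|\gtrsim\sqrt{Q_{j-1}}\ge\mu^{j-3}\sqrt{Q_2}\qquad(j\ge3).
\]
Since $\|w\|\ge|J_j|/r$, the inequality follows.

By Remark~\ref{rem:periodic} almost every orbit makes passages, and by the ergodic theorem it does so with positive frequency. So one exponent is positive, and area preservation makes the other negative.
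\end{proof}

\section{Approximation by the flat limit}\label{sec:approx}

This section proves Proposition~\ref{prop:gamma}. All implicit constants are uniform for small $\e$ and for $g$ in a preliminary neighborhood of $g_0$.

\subsection{A single reflection}
Let $n=1$, with reflection point $q=(x,\e g(x))$. The incoming line passes above or through $A$, and the outgoing line above or through $B$. If $q$ is not a corner, then $2\theta$ is at least the angle between $\overrightarrow{Aq}$ and $\overrightarrow{qB}$. The slopes of these vectors differ by
\[
2\e|g(x)|/(1-x^2)\ge\e\min g''.
\]
If $q$ is a corner, then $\theta$ is at least the angle between $\Gamma$ and $\overline{AB}$. Since $\kappa\le\e\max g''$, this proves (1). The first claim of (2) holds because all chords and tangents of $\Gamma$ have slope $O(\e)$.

\subsection{Long series}
Following Donnay \cite{Do91}, we use Lazutkin's coordinates \cite{La73}. We normalize them as
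\[
X=\int(\kappa/\e)^{2/3}\,ds,\qquad Y=4(\kappa/\e)^{-1/3}\,\frac{\sin(\theta/2)}{\e}.
\]
In these coordinates the map from one reflection on $\Gamma$ to the next is
\begin{equation}\label{eq:laz}
(X,Y)\mapsto\big(X+Y+Y^3b_1(X,Y),\ Y+Y^4b_2(X,Y)\big).
\end{equation}
The functions $b_i$ are uniformly bounded in $C^1$. Indeed, the outgoing slope $p_+$ is a smooth function of $(x,\theta/\e,\e)$, also at $\e=0$. The next reflection point $\tilde x$ solves
\[
(\tilde x-x)\,g[x,x,\tilde x]=p_+-g'(x),
\]
where the second divided difference $g[x,x,\tilde x]$ is smooth and positive. So the map is smooth in $(X,Y,\e)$ up to $Y=0$ and $\e=0$. Its derivatives of any fixed order are controlled by $\min g''$ and finitely many derivatives of $g$. Taylor's formula gives the claim.

Suppose that $Y$ is small at one reflection of a series. The total change of $X$ is bounded, so by \eqref{eq:laz} the value of $Y$ stays within a factor $2$ along the series. The first and last reflections are then within $O(Y)$ of the corners, and $n\asymp1/Y$. Conversely, a series with large $n$ has a short chord, hence a small value of $Y$. Thus $Y\asymp1/n$ for large $n$, while $Y$ is bounded below on series of bounded length.

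Let $n$ be large, and write $W=|\delta X_1|+n|\delta Y_1|$ for a beam along the series. Differentiating \eqref{eq:laz} and applying Gronwall's inequality gives $|\delta X_i|+n|\delta Y_i|=O(W)$ at every reflection. Summing the error terms, we obtain
\begin{equation}\label{eq:shear}
\delta X_i=\delta X_1+(i-1)\,\delta Y_1+O(W/n^2),\qquad
\delta Y_i=\delta Y_1+O(W/n^3).
\end{equation}

\emph{Beams focused near the center.} Let $J(f)=0$ and $J'(f)=1$, where $|x(f)|\le1/2$. At the first reflection $|J|\asymp1$ and $\sin\theta\asymp\e/n$. So \eqref{eq:J} gives
\[
|\delta s_1|\asymp n/\e,\qquad \delta\theta_1=\kappa\,\delta s_1\,(1+O(1/n)).
\]
Hence $\delta Y_1=(2+O(1/n))\,\delta X_1$. By \eqref{eq:shear}, $\delta X_n=(2n+O(1))\,\delta X_1$ and $\delta Y_n=O(\delta X_n/n)$. After the last reflection we therefore have
\[
|J'|=\kappa|\delta s_n|(1+O(1/n))\asymp n^2,\qquad J=O(J'/n).
\]
A point $f'$ with $|x(f')|\le1/2$ is at distance $\asymp1$ from the last reflection point. So $|D(f,f')|\asymp n^2$. At each reflection the vector of the beam has norm $O(n^2/\e)$, which gives (3).

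\emph{Beams from an entry corner.} Regard $A$ as reflection number $0$, with $\delta X_0=0$ and $\delta\theta_0=1$. Then $|\delta Y_0|\asymp1/\e$, and \eqref{eq:shear} with shifted indices gives $\delta X_i=(i+O(1/n))\,\delta Y_0$. As before, the outgoing beam has $|J'|\asymp n$ and $J=O(J'/n)$. So $|D(A,f')|\asymp n$ for $|x(f')|\le1/2$. If $B$ is an exit corner, regard it as reflection number $n+1$. Then
\[
|D(A,B)|=\sin\theta_{n+1}\,|\delta s_{n+1}|\asymp1.
\]
The bound for $D(f,B)$ follows by time reversal.

This proves (2) and (3) for all $n$ greater than a uniform $N$.

\subsection{Series of bounded length}
Suppose that the bound on $D$ in (2) fails for $n\le N$, however we choose the constants. Then there are $g_i\to g_0$, $\e_i\to0$ and $\delta_i\to0$, with series and points for which $D(f_i,f_i')\to0$. Along these series $\theta/\e_i$ is bounded above and below, and so are the lengths of the chords. A subsequence therefore converges to a flat series of $g_0$. Entry and exit corners remain such in the limit, and points with $|x|\le\delta_i$ converge to centers. This contradicts admissibility.

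Finally, let $2\le n\le N$. A beam with $J(f)=0$ and $J'(f)=1$ has bounded data $(J,J')$ along the series, and $\sin\theta\asymp\e$. Its vectors thus have norm $O(1/\e)$, so (3) follows from (2). Decreasing $\delta$ so that $\Lambda\delta\le1$ completes the proof of Proposition~\ref{prop:gamma}.\qed

\section{The hyperbola}\label{sec:hyp}

After a vertical translation, the graph of $g_a$ is the curve
\[
(x,\eta)=(a\tan t,\ a/\cos t),\qquad |t|\le T:=\arctan(1/a)<\pi/2.
\]
We label the points of any nonvertical line, including its point at infinity, by $t$ modulo $\pi$, where $x=a\tan t$. The center has label $0$.

\begin{proposition}\label{prop:hyp}
The profile $g_a$ is admissible.
\end{proposition}

\begin{proof}
For $0<\sigma<\pi/2$, let $L(m,\sigma)$ be the line $\eta\cos\sigma=x\sin m+a\cos m$. Its height at the label $t$ is
\begin{equation}\label{eq:height}
\frac{a\cos(t-m)}{\cos t\,\cos\sigma}.
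\end{equation}
So it lies on or above the graph exactly where $\cos(t-m)\ge\cos\sigma$. Its slope is $\sin m/\cos\sigma$, while the graph has slope $\sin t$. Hence the law \eqref{eq:flat} reflects $L(t-\sigma,\sigma)$ at the label $t$ into $L(t+\sigma,\sigma)$. Each reflection thus acts by
\[
(m,\sigma)\mapsto(m+2\sigma,\sigma).
\]
This is the flat limit of the classical fact that conics have confocal caustics.

A flat series that contains a chord consists of lines $L(m_i,\sigma)$ with $m_i=m_0+2i\sigma$, $0\le i\le n$, and $\sigma\le T$. Its reflection points have labels $t_i=m_i-\sigma$. The conditions on $A$ and $B$ read
\begin{equation}\label{eq:complete}
t_1-2\sigma\le-T,\qquad t_n+2\sigma\ge T.
\end{equation}
Differentiating \eqref{eq:height} shows that the beam $(\delta m,\delta\sigma)$ is focused at the label $f$ given by $\cot(f-m)=-(\delta m/\delta\sigma)\cot\sigma$. Therefore $D(f,f')=0$ if and only if
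\begin{equation}\label{eq:conj}
\cot(f'-m_n)=\cot(f-m_0)-2n\cot\sigma.
\end{equation}

\emph{Two centers, $n\ge2$.} We have $t_1+2\sigma\le T$, which together with \eqref{eq:complete} gives $t_1\le0$. Likewise $t_n\ge0$. So $-m_0$ and $m_n$ lie in $[\sigma,2T]\subset(0,\pi)$, and
\[
\cot(-m_0)+\cot m_n\le2\cot\sigma<2n\cot\sigma.
\]
Thus \eqref{eq:conj} fails for $f=f'=0$.

\emph{An entry corner.} Here $f=m_0-\sigma$, and \eqref{eq:conj} becomes $\cot(f'-m_n)=-(2n+1)\cot\sigma$. This means that $f'\in(t_n,t_n+\sigma)$ modulo $\pi$. Since $t_n-2\sigma\ge-T$, \eqref{eq:complete} again gives $t_n\ge0$. So this interval lies in $(0,2T)\subset(0,\pi)$, and $f'$ is not the center. Nor is $f'$ an exit corner, whose label would be $t_n+2\sigma$, because $2\sigma<\pi$.

The case of an exit corner follows by symmetry.
\end{proof}

\begin{proposition}\label{prop:notAF}
If $g$ is close to $g_a$ and $\e$ is small, then some parallel beam is diverging when it leaves $\Gamma$.
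\end{proposition}

\begin{proof}
Choose $\xi$ with $a<\xi<\min\{1,\sqrt3\,a\}$. Consider the flat series of $g_a$ through the horizontal chord from $x=-\xi$ to $x=\xi$. It has $\tan\sigma=\xi/a>1$, so $\sigma<T<3\sigma$. Hence it has exactly two reflections, and \eqref{eq:complete} holds strictly.

The chord has length $\tau=2\xi$. At both of its ends $\lambda=2g_a''(\xi)/g_a'(\xi)$, so
\[
\lambda\tau=\frac{4a^2}{a^2+\xi^2}\in(1,2).
\]
The parallel beam $(J,J')=(1,0)$ leaves the second reflection with
\[
J=1-\lambda\tau<0,\qquad J'=-\lambda(2-\lambda\tau)<0.
\]
It is therefore diverging. All these inequalities are strict, so they persist for nearby $g$ and small $\e$.
\end{proof}

\section{Singularity curves}\label{sec:sing}

We return to the setting of Section~\ref{sec:exp}. Let $\Sg^+$ and $\Sg^-$ be the closures of the sets of interior points of $M$ whose next, respectively previous, collision is at a corner. Put
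\[
\R^\pm_1=\partial M\cup\Sg^\pm,\qquad \R^\pm_{k+1}=\R_k^\pm\cup\F^{\mp1}(\R^\pm_k).
\]
The curves of $\R^-_k$ in the interior of $M$ are traced by the rays that issue from a corner. Their tangent vectors are therefore beams focused at that corner.

\begin{proposition}[Alignment]\label{prop:align}
Along a generalized orbit that starts at a corner, the beam focused at that corner has $Q>0$ in every $C$-series. If the orbit later reaches a corner, then the beam is not focused there.
\end{proposition}

\begin{proof}
Suppose that the orbit begins with a $C$-series. The corner lies on the circle, so the beam has data $(d,1)$ at the first midpoint. Hence $Q>0$ in this series.

Suppose instead that it begins with a $\Gamma$-series. That series has an entry corner, so it is grazing. By Lemma~\ref{lem:bad} and Proposition~\ref{prop:gamma}(2), $J$ does not vanish on $[m_1,u_1]$. Thus $Q=h_1J(m_1)J(u_1)>0$ in the following $C$-series. In either case, Corollary~\ref{cor:cone} keeps $Q$ positive from then on.

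For the second claim, note that reflections do not change $|J|$. So we may assume that the final corner is reached by a flight of positive length. If there is no reflection on the way, the claim is trivial. If all reflections are on $\Gamma$, it is Proposition~\ref{prop:gamma}(2). Otherwise the orbit contains a $C$-series, in which the beam has $Q>0$. If the beam were focused at the final corner, then time reversal would give $Q<0$ in the same series.
\end{proof}

\begin{proposition}[Regularity]\label{prop:reg}
Each $\R_k^\pm$ is a finite union of compact smooth arcs that meet only at endpoints. Only countably many orbits join a corner to a corner.
\end{proposition}

\begin{proof}
By time reversal it suffices to treat $\R^-_k$. Parametrize the rays from a corner by their angle $t$, and let $z_k(t)\in M$ be the $k$-th collision. We show by induction on $k$ that the range of $t$ splits into finitely many open intervals with the following properties. On each interval the first $k$ collisions avoid the corners, and each endpoint $t_0$ is of one of two types:
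\begin{enumerate}
\item[(i)] the orbits converge to a generalized orbit, and $z_k$ extends across $t_0$ as a smooth immersion;
\item[(ii)] $z_k$ converges to a vector tangent to a wall at a corner, pointing along that wall, and $z_k$ extends as a smooth immersion after a change of parameter.
\end{enumerate}
For $k=1$ we cut at the direction of the other corner. The two tangent directions are of type (ii).

Near an endpoint of type (ii), the next collision is on the same wall and close to the same corner. The map $\F$ extends to tangent vectors as a local diffeomorphism. So type (ii) persists, and no cut is needed nearby.

Elsewhere on the closed interval, the outgoing line $L(t)$ depends smoothly on $t$. By Proposition~\ref{prop:align}, the signed distance from a corner to $L(t)$ has only simple zeros. We cut at these finitely many zeros, and let $t_0$ be an endpoint of one of the resulting intervals.

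If $L(t_0)$ meets the next wall transversally, then the implicit function theorem gives type (i). Otherwise, by strict convexity, $z_k(t_0)$ is based at a corner, and $L(t_0)$ is tangent there to the other wall. The map that sends a vector on that wall to its incoming line has a fold along the tangent vectors. The zero at $t_0$ is simple, so the curve $L(t)$ is transverse to the curve of tangent lines. Hence $\sqrt{|t-t_0|}$ is a smooth parameter for $z_{k+1}$, and $\theta$ has nonzero derivative in this parameter. This is type (ii), and the induction is complete.

Since $\F$ is injective, the open arcs so obtained are disjoint. Their endpoints lie in $\R_k^-$. Subdividing at these finitely many points gives the first claim. The second holds because each step requires finitely many cuts.
\end{proof}

\section{Local ergodicity conditions and global ergodicity}\label{sec:erg}

\subsection{The local ergodic theorem}
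We use the theorem of Del Magno and Markarian \cite[Theorem 4.1]{DM13}, which extends that of Liverani and Wojtkowski \cite{LW95}. Billiard maps of piecewise smooth tables such as ours satisfy its standing assumptions, the Katok--Strelcyn conditions \cite{KS86,CM06}. We state the theorem in dimension two.

A cone field is given by two transverse line fields. Its quadratic form is the area spanned by the two components of a vector. Two cone fields are \emph{jointly invariant} if forward iterates map each into the other whenever an orbit passes from one domain to the other.

An interior point $z$ is \emph{sufficient} if there are integers $l$ and $N>0$ such that $\F^l$ is a local diffeomorphism at $z$, and $\F^lz$ has a neighborhood $U$ with two properties. First, $U\cap\R^-_N=\emptyset$. Second, $U\cup\F^{-N}U$ carries a continuous invariant cone field $\Cone$ whose quadratic form is multiplied by a factor greater than $9$ under $D\F^N$, uniformly on the cones over $\F^{-N}U$.

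An interior point is \emph{u-essential} if for every $\alpha>0$ it has a neighborhood $V$ with the following property. For some $n>0$ we have $V\cap\R_n^+=\emptyset$, and $V\cup\F^nV$ carries a continuous invariant cone field whose form at $D\F^nv$ exceeds $\alpha$ for all unit vectors $v$ in the cones over $V$. Time reversal defines \emph{s-essential} points.

\begin{theorem}[\cite{DM13}]\label{thm:LET}
Let $z$ be sufficient, and assume the following.
\begin{itemize}
\item[L1.] Each $\R_k^\pm$ is a finite union of compact $C^2$ arcs that meet only at endpoints.
\item[L2.] The tangents of $\R_k^-$ lie in $\Cone$ on $\F^{-N}U$. The tangents of $\R_k^+$ lie in the complementary cones on $U$.
\item[L3.] Almost every point of $\Sg^-$ is u-essential and almost every point of $\Sg^+$ is s-essential, with cone fields that are jointly invariant with $\Cone$.
\item[L4.] There is a constant that bounds $\|D\F^{-k}\|$ on the tangent lines of the unstable manifold of almost every point of $U$, and $\|D\F^{k}\|$ on those of its stable manifold, for all $k>0$.
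\end{itemize}
Then some neighborhood of $z$ is contained, modulo a null set, in one Bernoulli component of $\F$.
\end{theorem}

In \cite{DM13}, L4 is required only for those iterates that land near $\Sg^\mp$. A Bernoulli component is one of the cyclically permuted pieces of an ergodic component, on which the return map is Bernoulli.

\begin{proposition}[Local ergodicity]\label{prop:local}
Let $z$ be an interior point of $M$. Suppose that its forward orbit or its backward orbit avoids the corners and meets $\Gamma$. Then a neighborhood of $z$ lies, modulo a null set, in one Bernoulli component.
\end{proposition}

\begin{proof}
By time reversal we may assume that the hypothesis holds for the forward orbit. By Remark~\ref{rem:periodic}, this orbit makes infinitely many passages. Choose $0<l-N<l$ such that $\F^{l-N}z$ and $\F^lz$ lie in $M^\circ$ and are separated by $j$ passages, where $(1+2c_2^2)^j>9$. Let $U$ be a small neighborhood of $\F^lz$ such that $U\cup\F^{-N}U$ has compact closure in $M^\circ$. By Corollary~\ref{cor:cone}, $z$ is sufficient for the cone field $\Cone$ of Section~\ref{sec:exp}.

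Time reversal preserves $M^\circ$ and exchanges $\Cone$ with $\Cone'$. So it is enough to check one half of each of L2--L4.

\emph{L1 and L2.} These are Propositions~\ref{prop:reg} and~\ref{prop:align}.

\emph{L3.} By Proposition~\ref{prop:reg} and Remark~\ref{rem:periodic}, all but countably many $y\in\Sg^-$ have a forward orbit that avoids the corners and makes infinitely many passages. Fix such a $y$. Choose a large $n$ with $\F^ny\in M^\circ$, and a small neighborhood $V$ of $y$. On $\F^nV$ we use $\Cone$. On $V$ we pull back $\Cone$ from the first $C$-series that begins at a strictly later time. This cone field is continuous.

The $C$-series through the closure of $U\cup\F^{-N}U\cup\F^nV$ form a compact subset of $M^\circ$, and $y\notin M^\circ$. So we may shrink $V$ until it misses all these series. An orbit that leaves $V$ then reaches $U\cup\F^{-N}U\cup\F^nV$ no earlier than in the series that defines its cone. An orbit that enters $V$ has its cone there defined by a series that is still to come. Invariance and joint invariance now follow from Corollary~\ref{cor:cone}.

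For a unit vector in the cone over $V$, the second inequality in \eqref{eq:cone} bounds $Q$ from below after one further passage. The third makes $Q$ grow exponentially from then on. So $y$ is u-essential.

\emph{L4.} For almost every $y\in U$, the unstable manifold of $y$ and its backward images are tangent to $\Cone$ wherever they meet $M^\circ$ \cite[Section 3]{DM13}. This manifold is connected and its backward images avoid $\R_1^-$. Hence all its points have the same past sequence of walls as $y$. In particular, the number of earlier reflections in their current $C$-series is bounded on $U$. On these reflections $D\F^{-1}$ is a constant matrix. For all earlier reflections, Proposition~\ref{prop:unif} gives the required bound.

Theorem~\ref{thm:LET} now applies.
\end{proof}

\subsection{Global ergodicity}

\begin{proposition}\label{prop:global}
The map $\F$ is Bernoulli.
\end{proposition}

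\begin{proof}
By Remark~\ref{rem:periodic}, an interior point not covered by Proposition~\ref{prop:local} lies either on an orbit from a corner to a corner or on a periodic orbit that stays on $C$. Points of the first kind form a countable set by Proposition~\ref{prop:reg}.

An orbit of the second kind is an inscribed regular polygon or star that avoids an arc of angle $2\phi$. It therefore has at most $\pi/\phi$ vertices. So these points lie on finitely many lines $\theta=\mathrm{const}$ in $M_C$. Each of these lines also contains an open interval of points whose next collision is on $\Gamma$.

It follows that the points covered by Proposition~\ref{prop:local} contain a connected subset of full measure in $M_C$, and another in $M_\Gamma$. Each of $M_C$ and $M_\Gamma$ therefore lies, modulo a null set, in one Bernoulli component. Since $\F(M_C)\cap M_C$ has positive measure, the component that contains $M_C$ is invariant. Since $\F(M_\Gamma)\cap M_C$ has positive measure, this component contains $M_\Gamma$ as well.
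\end{proof}

\begin{remark}[Next steps]\hfill
\begin{enumerate}
\item Our set of tables is open with respect to perturbations of $\Gamma$, but we do not perturb $C$. That arc carries a family of diameters, which a perturbation can turn into a stable orbit. It would be interesting to find an example in which all walls can be perturbed.
\item The half-ellipse with axis ratio greater than $\sqrt2$ is the classical arc that is not absolutely focusing \cite{Do91}. It is not nearly flat, and our method does not decide whether it can be a wall of a hyperbolic billiard.
\end{enumerate}
\end{remark}

\begin{thebibliography}{BZZ16}
\bibitem[BG10]{BG10} L. Bunimovich and A. Grigo, \emph{Focusing components in typical chaotic billiards should be absolutely focusing}, Comm. Math. Phys. 293 (2010), 127--143.
\bibitem[BL08]{BL08} L. Bussolari and M. Lenci, \emph{Hyperbolic billiards with nearly flat focusing boundaries, I}, Physica D 237 (2008), 2272--2281.
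\bibitem[Bu79]{Bu79} L. Bunimovich, \emph{On the ergodic properties of nowhere dispersing billiards}, Comm. Math. Phys. 65 (1979), 295--312.
\bibitem[Bu92]{Bu92} L. Bunimovich, \emph{On absolutely focusing mirrors}, Lecture Notes in Math. 1514, Springer, 1992, 62--82.
\bibitem[Bu03]{Bu03} L. Bunimovich, \emph{Absolute focusing and ergodicity of billiards}, Regul. Chaotic Dyn. 8 (2003), 15--28.
\bibitem[BZZ16]{BZZ16} L. Bunimovich, H.-K. Zhang and P. Zhang, \emph{On another edge of defocusing: hyperbolicity of asymmetric lemon billiards}, Comm. Math. Phys. 341 (2016), 781--803.
\bibitem[CM06]{CM06} N. Chernov and R. Markarian, \emph{Chaotic Billiards}, Amer. Math. Soc., 2006.
\bibitem[DM13]{DM13} G. Del Magno and R. Markarian, \emph{A local ergodic theorem for non-uniformly hyperbolic symplectic maps with singularities}, Ergodic Theory Dynam. Systems 33 (2013), 983--1007; arXiv:1010.1229.
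\bibitem[DM17]{DM17} G. Del Magno and R. Markarian, \emph{On the Bernoulli property of planar hyperbolic billiards}, Comm. Math. Phys. 350 (2017), 917--955.
\bibitem[Do91]{Do91} V. Donnay, \emph{Using integrability to produce chaos: billiards with positive entropy}, Comm. Math. Phys. 141 (1991), 225--257.
\bibitem[FH25]{FH25} W. Fan and B. Hasselblatt, \emph{Ergodicity of asymmetric lemon billiards}, arXiv preprint, October 2025.
\bibitem[FH26a]{FH26a} W. Fan and B. Hasselblatt, \emph{Uniformly hyperbolic strictly convex billiards}, arXiv:2610.26441.
\bibitem[FH26b]{FH26b} W. Fan and B. Hasselblatt, \emph{Strictly convex ergodic billiards}, arXiv:2610.28247.
\bibitem[Gr26]{Gr26} A. Grigo, \emph{Existence of stable periodic orbits in billiards close to lemon and moon billiards}, arXiv:2603.00275.
\bibitem[JZ21]{JZ21} X. Jin and P. Zhang, \emph{Hyperbolicity of asymmetric lemon billiards}, Nonlinearity 34 (2021), 92--117.
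\bibitem[KS86]{KS86} A. Katok and J.-M. Strelcyn, \emph{Invariant Manifolds, Entropy and Billiards; Smooth Maps with Singularities}, Lecture Notes in Math. 1222, Springer, 1986.
\bibitem[La73]{La73} V. Lazutkin, \emph{The existence of caustics for a billiard problem in a convex domain}, Math. USSR Izv. 7 (1973), 185--214.
\bibitem[LW95]{LW95} C. Liverani and M. Wojtkowski, \emph{Ergodicity in Hamiltonian systems}, Dynamics Reported (N.S.) 4, Springer, 1995, 130--202.
\bibitem[Ma88]{Ma88} R. Markarian, \emph{Billiards with Pesin region of measure one}, Comm. Math. Phys. 118 (1988), 87--97.
\bibitem[Wo86]{Wo86} M. Wojtkowski, \emph{Principles for the design of billiards with nonvanishing Lyapunov exponents}, Comm. Math. Phys. 105 (1986), 391--414.
\end{thebibliography}
\end{document}
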